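\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Cl}{\mathcal{C}l}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The Kuga--Satake construction and the integral Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

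\begin{abstract}
We show that the Kuga--Satake variety of a very general polarized K3 surface of any degree
violates the integral Hodge conjecture, for curves and in codimension two, and that the
Kuga--Satake embedding is not induced by a two-dimensional cycle with integer coefficients.
The same holds for hyperk\"ahler varieties of $K3^{[m]}$ and $OG10$ type. The obstruction
comes from comparing several type III degenerations.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be an even lattice of signature $(2,n)$. We put $Q(v)=\frac12(v,v)$ and let
$\Cl(L)$ be the integral Clifford algebra, with relations $v^2=Q(v)$. A Hodge structure of
K3 type on $L$ turns $\Cl(L)_\R/\Cl(L)$ into an abelian variety, the Kuga--Satake variety
\cite{KS}. The even subalgebra $\Cl^+(L)$ gives the even Kuga--Satake variety.

When $L$ is the primitive cohomology of a K3 surface or of a hyperk\"ahler variety, the
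Hodge conjecture predicts that this construction is realized by algebraic cycles with
rational coefficients. This is known in some cases of small rank, see e.g.\
\cite{Pa,V2,Fl}. A proof for all K3 surfaces was announced in \cite{O}; see however
\cite{LS}. Schreieder and Soldatenkov \cite{SS} studied the geometry of Kuga--Satake
varieties through their degenerations. In this paper we use these degenerations to show that
the prediction is false with integer coefficients.

We say that $L$ is \emph{large} if its bilinear form has rank at least $10$ modulo $2$.
Passing to a primitive sublattice of corank one lowers the rank modulo $2$ by at most two.
Hence the primitive cohomology of any polarized K3 surface, or of any polarized variety of
$K3^{[m]}$ or $OG10$ type, is large. So are the transcendental lattice of a projective K3
surface of Picard number at most $6$ and, after a change of sign, the primitive cohomology
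of a cubic fourfold. A class is called algebraic if it is a $\Z$-linear combination of
classes of subvarieties.

\begin{thm}\label{thm:IHC}
Let $L$ be large, and let $A$ be the Kuga--Satake variety, or the even Kuga--Satake
variety, of a very general Hodge structure of K3 type on $L$. Then each of the groups
$H^4(A,\Z)$ and $H_2(A,\Z)$ contains a Hodge class no odd multiple of which is algebraic.
\end{thm}

The second result concerns the correspondence itself. Let $(X,h)$ be a polarized
hyperk\"ahler variety with even Beauville--Bogomolov lattice $V=H^2(X,\Z)$. Let $A$ be the
abelian variety with $H_1(A,\Z)=\Cl(V)$, and let $\hat A$ be its dual. Left multiplication
defines the Kuga--Satake embedding
$$
\ks\colon H^2(X,\Z)\longrightarrow \End(\Cl(V))=H_1(A,\Z)\otimes H_1(\hat A,\Z)
\subset H_2(A\times\hat A,\Z).
$$
It is induced by an integral Hodge class in $H_4(X\times A\times\hat A,\Z)$. The
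Kuga--Satake Hodge conjecture says that some nonzero multiple of this class is algebraic.

\begin{thm}\label{thm:ks}
Let $(X,h)$ be a very general member of any component of the moduli space of polarized K3
surfaces, or of polarized varieties of $K3^{[m]}$ or $OG10$ type. Then no odd multiple of
$\ks$ is induced by a two-dimensional cycle with integer coefficients on
$X\times A\times\hat A$.
\end{thm}

Both theorems follow from one statement about modules over the Clifford algebra. A
\emph{Clifford lattice} is a nonzero left $\Cl(L)$-module $H$ which is free of finite rank
over $\Z$. A Hodge structure of K3 type on $L$ determines an abelian variety $A_H$ with
$H_1(A_H,\Z)=H$, see Section \ref{sec:prelim}.

\begin{thm}\label{thm:main}
Let $L$ be large and let $H$ be a Clifford lattice of rank $2g$. Let $A=A_H$ be the abelian
variety attached to a very general Hodge structure of K3 type on $L$, and let $p$ be the
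first Chern class of the Poincar\'e bundle on $A\times\hat A$. Then no odd multiple of
either of the integral classes
$$
\frac{p^2}{2},\qquad \frac{p^{2g-1}}{(2g-1)!}
$$
is algebraic.
\end{thm}

In particular, the Fourier transform $e^p$ of $A$ does not lift to the integral Chow ring.
The link between such lifts, curve classes and Jacobians is due to Beckmann and de Gaay
Fortman \cite{BGF} and to Voisin \cite{V3}. In our case it gives the following.

\begin{cor}\label{cor:Jac}
Let $A$ be as in Theorem \ref{thm:IHC} or Theorem \ref{thm:main}. Then multiplication by an
odd integer on $A$ does not factor through a product of Jacobians of curves. In particular,
$A$ is not a direct factor of such a product, and it is not a Prym--Tyurin variety of odd
exponent.
\end{cor}

The first abelian varieties violating the integral Hodge conjecture were found by Engel, de
Gaay Fortman and Schreieder \cite{EGFS}; see also \cite{ES}. They include very general
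principally polarized abelian varieties of dimension at least four. That argument uses
degenerations governed by regular matroids, in which the monodromy logarithms around the
coordinate hyperplanes have rank one. Kuga--Satake families have no such degenerations: by
\cite[Proposition 4.1]{SS}, the rank of a nonzero monodromy logarithm is a quarter or a half
of the first Betti number.

We use a different obstruction. A class $\alpha$ in the homology of a torus can be
represented by a sum $\ell$ of real subtori. If it is also represented by an algebraic cycle
$Z$, then $Z-\ell$ has a real Abel--Jacobi invariant, a variant of the harmonic volume of
B.~Harris \cite{Ha}. We prove three things about this invariant.
\begin{enumerate}
\item Along a type III degeneration, some of its components tend to explicit elements of
$\frac12\Z/\Z$ which depend only on $\ell$. This follows from an isoperimetric inequality
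(Section \ref{sec:volume}).
\item If $Z$ exists on the very general fibre, then a large part of the invariant is constant
on the period domain (Section \ref{sec:rigid}). This is the infinitesimal vanishing theorem
of Green, Voisin and Nori \cite{Gr,No}, worked out for Hermitian symmetric domains by Keast
and Kerr \cite{KK}.
\item The limits at different cusps are incompatible. This is seen from a relation between
seven isotropic vectors, indexed by the points of the Fano plane (Section \ref{sec:seven}).
\end{enumerate}
The idea of moving information from a special fibre around a family by rigidity and
monodromy is inspired by Totaro's work on Chow groups modulo $2$ \cite{To}. The $2$-torsion
in (1) is a geometric form of the classes of Charlap and Vasquez \cite{CV}.

Our results concern only the prime $2$, and they neither prove nor disprove the rational
Kuga--Satake conjecture. One may also regard the Kuga--Satake embedding as a map to
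$H^2(A\times\hat A,\Z)$ instead of $H_2(A\times\hat A,\Z)$. Algebraicity of the two forms is
equivalent over $\Q$, but we do not decide the integral question for the cohomological form,
see Remark \ref{rem:limits}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Families attached to Clifford lattices}
Until the end of Section \ref{sec:seven} we fix a large lattice $L$ and a Clifford lattice
$H$ of rank $2g$. Let $G=\Spin(L_\Q)$, and let $\DD$ be a connected component of
$$
\{[\sigma]\in\mathbb P(L_\C)\mid Q(\sigma)=0,\ (\sigma,\bar\sigma)>0\}.
$$
The group $G(\R)$ is connected and acts on $\DD$. A property holds for a very general point
if it holds outside a countable union of proper closed analytic subsets. For
$z=[\sigma]\in\DD$ we put
$$
A_z=A_{H,z}=H_\C/(\sigma H_\C+H).
$$
For $H=\Cl(L)$ this is the Kuga--Satake construction, in the form given in
\cite[Section 3.2]{SS}, and it has a $G$-invariant polarization independent of $z$. The
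algebra $\Cl(L)_\Q$ is semisimple, so every $H_\Q$ is a direct summand of a free module.
Hence the $A_z$ form a polarized family of abelian varieties for every $H$.

Choose a sufficiently small torsion-free congruence subgroup $\Gamma\subset G(\Q)$
preserving $L$ and $H$. By \cite{BB,Bo}, the quotient $S=\Gamma\backslash\DD$ is a smooth
quasi-projective variety and the family descends to an abelian scheme over $S$.

We write $Y_z=A_z\times\hat A_z$. Its underlying real torus is always
$$
\T=\Lambda_\R/\Lambda,\qquad \Lambda=H\oplus H^*.
$$
Fix a $G$-invariant alternating form on $\Lambda$ which polarizes all $Y_z$. It defines a
flat K\"ahler metric on $Y_z$, and thus norms $\|\cdot\|_z$ on the spaces
$\ext^k\Lambda_\R^*$ of translation-invariant forms. They satisfy
\begin{equation}\label{eq:norm}
\|\eta\|_{\gamma z}=\|\gamma^{-1}\eta\|_z\qquad\text{for }\gamma\in G(\R).
\end{equation}

\subsection{Isotropic vectors}\label{subsec:isotropic}
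Let $e\in L_\Q$ be a nonzero isotropic vector. Let $W_e\subset H$ be the kernel of
multiplication by $e$, and let $W_e^\perp\subset H^*$ be its annihilator. Both sublattices
are saturated. By the proof of \cite[Proposition 4.1]{SS}, the lattice $W_e$ is the lowest
step of the weight filtration of a type III degeneration at the cusp $e$.

Choose an isotropic vector $e'$ with $(e,e')=1$. Then $ee'$ and $e'e$ are complementary
idempotents, and $ee'$ projects onto $W_e\otimes\Q$. The formula
$$
\lambda_e(s)=s\,ee'+s^{-1}e'e
$$
defines a cocharacter of $G$. Its eigenvalues on $H_\Q$ and $H_\Q^*$ are $s^{\pm1}$, and it
acts by $s$ on both $W_e$ and $W_e^\perp$. We use the same notation over $\Z_2$ and $\Q_2$.

Since $L$ has rank at least $10$, the group $G$ has absolute rank $r\geq5$. Over an
algebraically closed field, a choice of $r$ mutually orthogonal pairs $(e_i,e_i')$ gives a
maximal torus. We write weights as $\mu=(\mu_1,\dots,\mu_r)$, where $\lambda_{e_i}(s)$ acts
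by $s^{2\mu_i}$. Dominant weights satisfy $\mu_1\geq\dots\geq\mu_{r-1}\geq|\mu_r|$. All
weights of $H$ and $H^*$ are of the form $(\pm\frac12,\dots,\pm\frac12)$.

\subsection{The two classes}\label{subsec:classes}
Fix a basis $h_1,\dots,h_{2g}$ of $H$, with dual basis $h_i^*$. Up to sign and Poincar\'e
duality, the classes in Theorem \ref{thm:main} are
\begin{equation}\label{eq:classes}
\rho=\sum_i h_i\wedge h_i^*\in\ext^2\Lambda,\qquad
\frac{p^2}2=\sum_{i<j}h_i^*\wedge h_i\wedge h_j^*\wedge h_j\in\ext^4\Lambda^*.
\end{equation}
The class $\rho$ is the identity in $\End(H)=H\otimes H^*\subset H_2(\T,\Z)$.

We treat both classes at once. We denote either of them by $\alpha\in H_{2d}(\T,\Z)$, so
that $d=1$ or $d=2g-2$. In both cases there is a $G$-equivariant isomorphism
\begin{equation}\label{eq:identify}
H^{2d+1}(\T,\Z)\simeq\ext^3(H\oplus H^*).
\end{equation}
For $d=1$ it comes from $\Lambda^*=H^*\oplus H$, and for $d=2g-2$ from Poincar\'e duality.

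For $\tau\in H\otimes H\otimes H^*$ we denote by $\bar\tau$ its image in the direct summand
$\ext^2H\otimes H^*$ of \eqref{eq:identify}. Using coordinates in the chosen bases, we define
a homomorphism
$$
\Phi\colon H\otimes H\otimes H^*\longrightarrow\Z/2,\qquad
\Phi(a\otimes b\otimes y)=\sum_i a_ib_iy_i .
$$

\begin{lem}\label{lem:basis}
The restriction of $\Phi$ to the kernel of $\tau\mapsto\bar\tau$ does not depend on the
basis. The same holds over $\Z_2$.
\end{lem}

\begin{proof}
The kernel consists of the tensors which are symmetric in the first two factors. It is
spanned by the tensors $a\otimes a\otimes y$, and
$\Phi(a\otimes a\otimes y)\equiv y(a)$ modulo $2$.
\end{proof}

\section{Volumes bounded by degenerating cycles}\label{sec:volume}

\subsection{Linear cycles}
We regard chains as integral currents \cite{Fe}. If $C=\partial\Omega$ is a null-homologous
$k$-cycle on $\T$, we define
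$$
\nu(C)\colon\ext^{k+1}\Lambda^*\longrightarrow\R/\Z,\qquad
\eta\longmapsto\int_\Omega\eta .
$$
This does not depend on $\Omega$.

A \emph{linear $k$-cycle} is a finite sum $\ell=\sum_jT_j$, where each $T_j$ is the
push-forward of the fundamental cycle under a homomorphism $\R^k/\Z^k\to\T$. The expansions
\eqref{eq:classes} represent $\alpha$ by a linear cycle $\ell_\alpha$, with one coordinate
subtorus for each term.

\begin{lem}\label{lem:linear}
Let $\ell=\sum_jT_j$ be a null-homologous linear $k$-cycle on $\R^{k+1}/\Z^{k+1}$. Then
$\ell$ is the boundary of the current defined by an integer-valued function $f$ with
$$
\int f\equiv\tfrac12\,\#\{j\mid [T_j]\not\equiv0\bmod 2\}\pmod\Z .
$$
\end{lem}

\begin{proof}
Each nonzero $T_j$ is $m_j$ times the kernel of a primitive character $\chi_j$ with values
in $\R/\Z$, where the kernel is cooriented by $d\chi_j$. Let $\{\chi_j\}\in[0,1)$ denote the
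fractional part. As currents, $d\{\chi_j\}=d\chi_j-\delta_{\ker\chi_j}$. Since $\ell$ is
null-homologous, we have $\sum m_j\chi_j=0$. Therefore the function $\sum m_j\{\chi_j\}$ is
integer-valued, and its boundary is $\pm\ell$. Its integral is $\frac12\sum m_j$. Finally,
$m_j$ is odd if and only if $[T_j]$ is nonzero modulo $2$.
\end{proof}

\subsection{The isoperimetric estimate}
Let $\xi_0,\dots,\xi_{2d}\in\Lambda^*$. We put $\eta=\xi_0\wedge\dots\wedge\xi_{2d}$, and we
let $\eta_i$ be the same product with $\xi_i$ omitted. For a linear $2d$-cycle
$\ell=\sum T_j$, let $N(\ell,\xi)$ be the number of indices $j$ such that
$\int_{T_j}\eta_i$ is odd for at least one $i$.

\begin{lem}\label{lem:isoperimetric}
Let $z_k\in\DD$ be a sequence with $\|\eta_i\|_{z_k}\to0$ for all $i$. Let $Z_k^+$ and
$Z_k^-$ be effective $d$-dimensional algebraic cycles of bounded degree on $Y_{z_k}$. Assume
that $Z_k=Z_k^+-Z_k^-$ is homologous to a fixed linear cycle $\ell$. Then
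$$
\lim_{k\to\infty}\nu(Z_k-\ell)(\eta)=\tfrac12N(\ell,\xi)\quad\text{in }\R/\Z .
$$
\end{lem}

\begin{proof}
Consider the homomorphism $\pi=(\xi_0,\dots,\xi_{2d})\colon\T\to\R^{2d+1}/\Z^{2d+1}$, and
give the target its standard metric. The forms $\eta_i$ are the pull-backs of the coordinate
$2d$-forms. Hence the mass of $\pi_*Z_k$ satisfies
$$
\mathbf M(\pi_*Z_k)\leq\mathrm{vol}(Z_k^++Z_k^-)\sum_i\|\eta_i\|_{z_k}.
$$
By Wirtinger's theorem, the volume on the right is the degree divided by $d!$. So
$\mathbf M(\pi_*Z_k)\to0$. In particular the class $\pi_*[\ell]=\pi_*[Z_k]$ vanishes, and
Lemma \ref{lem:linear} gives an integer-valued function $f$ with boundary $\pi_*\ell$ and
$\int f\equiv\frac12N(\ell,\xi)$.

Write $Z_k-\ell=\partial\Omega_k$. The current $\pi_*\Omega_k$ has top dimension, so it is
given by an integer-valued function $f_k$, and $\int f_k=\int_{\Omega_k}\eta$. The
integer-valued function $F_k=f_k+f$ has boundary $\pi_*Z_k$. Its total variation is
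therefore $\mathbf M(\pi_*Z_k)$. Let $t_k=\int F_k$ be its mean. The $L^1$ Poincar\'e
inequality on the standard torus gives
$$
\mathrm{dist}(t_k,\Z)\leq\int|F_k-t_k|\leq c\,\mathbf M(\pi_*Z_k),
$$
where $c$ depends only on $d$. Thus $\int f_k$ tends to $-\int f$ in $\R/\Z$, as claimed.
\end{proof}

\subsection{The limit at a type III cusp}

\begin{prop}\label{prop:limit}
Let $e\in L_\Q$ be a nonzero isotropic vector and let $\DD^\circ\subset\DD$ be a dense
subset. There is a sequence $z_k\in\DD^\circ$ with the following property. Let $m>0$ be odd,
and let $Z_k$ be a cycle of class $m\alpha$ on $Y_{z_k}$ which is a difference of effective
cycles of bounded degree. Then
$$
\lim_{k\to\infty}\nu(Z_k-m\ell_\alpha)(\bar\tau)=\tfrac12\Phi(\tau)
\qquad\text{for all }\tau\in W_e\otimes W_e\otimes W_e^\perp .
$$
\end{prop}

\begin{proof}
Fix a nonempty relatively compact open subset $\mathcal U\subset\DD$, and choose
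$z_k\in\DD^\circ\cap\lambda_e(k)\,\mathcal U$. By \eqref{eq:norm}, the norm
$\|\cdot\|_{z_k}$ tends to zero on every sum of eigenvectors of $\lambda_e(s)$ whose
eigenvalues are positive powers of $s$.

Both sides of the formula are additive in $\tau$. We may thus assume that
$\tau=a\otimes b\otimes y$, where $a$ and $b$ belong to a basis of $W_e$, and $y$ belongs to
a basis of $W_e^\perp$. Then
\begin{equation}\label{eq:perp}
\sum_ia_iy_i=\sum_ib_iy_i=0.
\end{equation}
If $a=b$, then $\bar\tau=0$ and $\Phi(\tau)=0$. So we assume $a\neq b$. We will apply Lemma
\ref{lem:isoperimetric} with $\eta=\pm\bar\tau$. Since $m$ is odd, we have
$N(m\ell_\alpha,\xi)\equiv N(\ell_\alpha,\xi)$. All congruences in this proof are modulo $2$.

\smallskip\noindent{\bf Curves.}
Take $(\xi_0,\xi_1,\xi_2)=(a,b,y)$, regarded as elements of $\Lambda^*$. Then $\lambda_e(s)$
multiplies each $\eta_i$ by $s^2$, so the lemma applies. The linear map
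$(\xi_0,\xi_1,\xi_2)$ sends $h_i$ to $(0,0,y_i)$ and $h_i^*$ to $(a_i,b_i,0)$. The subtorus
of class $h_i\wedge h_i^*$ is therefore counted if and only if $y_i$ is odd and at least one
of $a_i,b_i$ is odd. By \eqref{eq:perp},
$$
N(\ell_\alpha,\xi)\equiv\sum_iy_i(a_i+b_i+a_ib_i)\equiv\Phi(\tau).
$$

\smallskip\noindent{\bf Codimension two.}
Complete $a,b,y$ to a basis of $\Lambda$ by vectors $x_0,\dots,x_{2d}$, and let $\xi_i$ be
the coordinate dual to $x_i$. Up to sign, $\eta$ is Poincar\'e dual to $a\wedge b\wedge y$,
and $\eta_i$ is Poincar\'e dual to $a\wedge b\wedge y\wedge x_i$. Hence $\eta_i$ is a sum of
eigenvectors with eigenvalues $s^2$ and $s^4$, and the lemma applies.

A subtorus is counted if and only if the contraction of its Poincar\'e dual $4$-form with
$a\wedge b\wedge y$ is nonzero modulo $2$. For the form
$h_i^*\wedge h_i\wedge h_j^*\wedge h_j$, this contraction is
$\pm(a_ib_j-a_jb_i)(y_ih_j-y_jh_i)$. Therefore
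$$
N(\ell_\alpha,\xi)\equiv\sum_{i\neq j}a_ib_j(y_i+y_j+y_iy_j).
$$
The same sum taken over all pairs $(i,j)$ vanishes by \eqref{eq:perp}. The terms with $i=j$
add up to $\Phi(\tau)$ modulo $2$. Hence $N(\ell_\alpha,\xi)\equiv\Phi(\tau)$.
\end{proof}

\section{Rigidity}\label{sec:rigid}

The weights of $\ext^2H\otimes H^*$ have coordinates $\pm\frac12$ or $\pm\frac32$.

\begin{defn}
Let $R_\C\subset\ext^2H_\C\otimes H_\C^*$ be the sum of all irreducible subrepresentations
whose highest weight satisfies $\mu_1=\mu_2=\frac32$. Let
$R=R_\C\cap(\ext^2H\otimes H^*)$.
\end{defn}

The Galois action on highest weights is through automorphisms of the Dynkin diagram. Since
$r\geq5$, it can only change the sign of $\mu_r$. Hence $R_\C$ is defined over $\Q$, and $R$
is a lattice in it. It defines a subvariation of Hodge structure of $H^{2d+1}(Y_z,\Z)$. We
twist the dual variation $R^*$ so that it has weight $-1$.

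The next lemma is a special case of the results of Keast and Kerr \cite{KK}. We include the
short proof.

\begin{lem}\label{lem:torsion}
Let $S'$ be a connected finite \'etale cover of a dense Zariski open subset of $S$. Then
every horizontal holomorphic section over $S'$ of the family of intermediate Jacobians
$J(R^*)$ is torsion.
\end{lem}

\begin{proof}
Consider the complex of sheaves
\begin{equation}\label{eq:dR}
F^0\xrightarrow{\ \nabla\ }F^{-1}\otimes\Omega^1\xrightarrow{\ \nabla\ }
F^{-2}\otimes\Omega^2\longrightarrow\cdots
\end{equation}
attached to $R^*$. We claim that it is exact in degrees $0$ and $1$.

At a point $[\sigma]\in\DD$, choose a maximal torus with $e_1=\sigma$ and $e_1'$
proportional to $\bar\sigma$. The Hodge component of type $(j,-1-j)$ is then the sum of the
weight spaces with first coordinate $j+\frac12$. The holomorphic tangent space of $\DD$ is
the abelian subalgebra $\mathfrak p^-\subset\mathrm{Lie}\,G_\C$ spanned by the root spaces
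with first coordinate $-1$. The graded pieces of \eqref{eq:dR} for the Hodge filtration are
homogeneous complexes of vector bundles, indexed by $j\geq0$. The fibre of the $j$-th piece
is the part with first coordinate $j+\frac12$ of the complex computing
$H^*(\mathfrak p^-,R_\C^*)$.

Let $E_\mu$ be irreducible with highest weight $\mu$. By Kostant's theorem
\cite[Theorem 5.14]{Ko}, the groups $H^0(\mathfrak p^+,E_\mu)$ and
$H^1(\mathfrak p^+,E_\mu)$ for the opposite subalgebra are irreducible representations of
the Levi subgroup, with highest weights
$$
\mu\qquad\text{and}\qquad(\mu_2-1,\mu_1+1,\mu_3,\dots,\mu_r).
$$
Some element of the Weyl group changes the sign of the first coordinate. So the first
coordinate equals $-\mu_1$ on $H^0(\mathfrak p^-,E_\mu)$ and $1-\mu_2$ on
$H^1(\mathfrak p^-,E_\mu)$. The constituents of $R_\C^*$ have $\mu_1=\mu_2=\frac32$, so both
numbers are negative. This proves the claim.

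Let $\tilde\nu$ be a local holomorphic lift of a horizontal section. Then $\nabla\tilde\nu$
is a closed section of $F^{-1}\otimes\Omega^1$. By the claim, there is a unique local
section $f$ of $F^0$ such that $\tilde\nu-f$ is flat. These flat lifts define a
monodromy-invariant element of $R_\C^*/R^*$. The monodromy group of $S'$ has finite index in
$\Gamma$, so it is Zariski dense in $G$ by Borel's density theorem. It has no nonzero
invariants in $R_\Q^*$, and hence none in $R_\Q^*\otimes_\Q(\C/\Q)$. The invariant element
therefore lies in $R_\Q^*/R^*$.
\end{proof}

For a nonzero isotropic vector $e\in L_\Q$, we put
$$
M_e=\{\tau\in W_e\otimes W_e\otimes W_e^\perp\mid\bar\tau\in R\}.
$$
Let $M\subset H\otimes H\otimes H^*$ be the sum of all the $M_e$.

\begin{prop}\label{prop:criterion}
Suppose that there is $\tau\in M$ with $\bar\tau=0$ and $\Phi(\tau)\neq0$. Then, for very
general $z\in\DD$, no odd multiple of $\alpha$ is algebraic on $Y_z$.
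\end{prop}

\begin{proof}
Suppose that the conclusion is false. Let $\mathcal Y\to S$ be the abelian scheme with
fibres $Y_z$. Its relative Hilbert scheme has countably many components. Hence, for some odd
$m>0$, the class $m\alpha$ is represented by a cycle on the geometric generic fibre. We
resolve the singularities of the components of this cycle and spread out. This gives:
\begin{itemize}
\item a connected finite \'etale cover $S'$ of a dense Zariski open subset
$S^\circ\subset S$;
\item smooth projective families $\mathcal Z^\pm\to S'$ with $S'$-morphisms to
$\mathcal Y_{S'}$, such that the push-forwards $Z_b^\pm$ of the fibres satisfy
$[Z_b^+-Z_b^-]=m\alpha$ for all $b\in S'$.
\end{itemize}
We put $Z_b=Z_b^+-Z_b^-$. The degrees of $Z_b^\pm$ do not depend on $b$.

The preimage $\DD^\circ$ of $S^\circ$ is connected and dense in $\DD$. Let $\tilde S$ be a
connected component of $S'\times_S\DD$. It is a finite covering of $\DD^\circ$. Over
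$\tilde S$ all fibres are identified with $\T$, so we may define
$$
\nu_b=\nu(Z_b-m\ell_\alpha)\in H_{2d+1}(\T,\R/\Z),\qquad b\in\tilde S.
$$
The families $\mathcal Z^\pm$ are locally trivial as families of differentiable manifolds.
It follows that $\nu_b$ depends continuously on $b$.

Multiplication by $-1$ fixes the current $\ell_\alpha$, because its summands are subtori of
even dimension. It acts by $-1$ on invariant forms of degree $2d+1$. Therefore
$$
2\nu_b=\nu(Z_b-[-1]_*Z_b).
$$
The group $H_{2d+1}(\T,\R/\Z)$ is the real torus underlying the intermediate Jacobian. Under
this identification, the right-hand side is the Abel--Jacobi invariant of the homologically
trivial algebraic cycle $Z_b-[-1]_*Z_b$. By Griffiths' theorem \cite[Chapter 7]{V1}, it
defines a horizontal holomorphic section over $S'$. Its image in $J(R^*)$ is torsion by
Lemma \ref{lem:torsion}.

Thus $b\mapsto\nu_b|_R$ is a continuous map from the connected space $\tilde S$ to the
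torsion subgroup of $\Hom(R,\R/\Z)$. It is constant; call its value $\phi$. For each $e$,
lift the sequence of Proposition \ref{prop:limit} to $\tilde S$. That proposition gives
$$
\phi(\bar\tau)=\tfrac12\Phi(\tau)\qquad\text{for all }\tau\in M_e .
$$
By additivity the same formula holds for all $\tau\in M$. This contradicts the hypothesis.
\end{proof}

\section{A relation between seven isotropic vectors}\label{sec:seven}

We now construct the tensor required by Proposition \ref{prop:criterion}. The construction
needs an isotropic subspace of dimension three. There is none over $\Q$, so we work over
$\Z_2$ and approximate. For a nonzero isotropic vector $u\in L_{\Q_2}$, we define the
$\Z_2$-module $M_u$ in the same way as $M_e$, using $H_{\Z_2}$ and $R\otimes\Z_2$.

\begin{lem}\label{lem:approx}
For every such $u$ we have $M_u\subset M\otimes\Z_2$.
\end{lem}

\begin{proof}
The quadric $Q=0$ in $\mathbb P(L_\Q)$ has a rational point by Meyer's theorem. Its rational
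points are thus dense in its $\Q_2$-points. The orbit map $\gamma\mapsto\gamma[u]$ is
smooth, so it is open on $\Q_2$-points. Hence there are $\gamma_k\in G(\Q_2)$ converging to
$1$, and isotropic vectors $e_k\in L_\Q$, with $\gamma_k[u]=[e_k]$. For large $k$, the
element $\gamma_k$ preserves $H_{\Z_2}$, and then $\gamma_kM_u=M_{e_k}\otimes\Z_2$. Any
$\tau\in M_u$ is the limit of the elements $\gamma_k\tau$, which lie in the closed submodule
$M\otimes\Z_2$.
\end{proof}

\begin{prop}\label{prop:relation}
There is $\tau\in M$ with $\bar\tau=0$ and $\Phi(\tau)\neq0$.
\end{prop}

\begin{proof}
The kernel of $\tau\mapsto\bar\tau$ on $M\otimes\Z_2$ is the completion of its kernel on
$M$. It is therefore enough to find $\tau$ in $M\otimes\Z_2$. By Lemma \ref{lem:basis}, we
may compute $\Phi(\tau)$ in any basis of $H_{\Z_2}$.

\smallskip\noindent{\bf A model for the Clifford lattice.}
Since $L$ is large, $L_{\Z_2}$ contains an even unimodular lattice of rank $10$. Such a
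lattice is the orthogonal sum of four hyperbolic planes and a plane with quadratic form $xy$
or $x^2+xy+y^2$, see \cite[\S1.8]{Ni}. Both of these forms represent $1$. We thus find
isotropic vectors $u_1,\dots,u_4,u_1',\dots,u_4'$ and a vector $w$ in $L_{\Z_2}$ with
$$
(u_i,u_i')=1,\qquad Q(w)=1,
$$
such that all other pairs of distinct vectors in this list are orthogonal.

Let $E=\langle u_1,u_2,u_3\rangle$ and $\Sigma=\ext^\bullet E$. The subalgebra of
$\Cl(L_{\Z_2})$ generated by the $u_i,u_i'$ with $i\leq3$ is $\End(\Sigma)$, where $E$ acts
by exterior multiplication. It commutes with the four elements
$$
\epsilon_{11}=u_4u_4',\qquad \epsilon_{12}=u_4w,\qquad
\epsilon_{21}=wu_4',\qquad \epsilon_{22}=u_4'u_4 .
$$
These are matrix units with $\epsilon_{11}+\epsilon_{22}=1$. They span $\End(F)$, where $F$
has a basis $f_1,f_2$ with $\epsilon_{ij}f_j=f_i$. By Morita equivalence,
$$
H_{\Z_2}=\Sigma\otimes F\otimes K
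$$
for a nonzero free $\Z_2$-module $K$. We use the product of the monomial basis of $\Sigma$,
the basis $f_1,f_2$, and any basis of $K$. Let $\kappa$ be one of the basis vectors of $K$.

Given tensors in $\Sigma\otimes\Sigma\otimes\Sigma^*$, $F\otimes F\otimes F^*$ and
$K\otimes K\otimes K^*$, we write $\boxtimes$ for their product in
$(H\otimes H\otimes H^*)_{\Z_2}$. The function $\Phi$ is the sum of the diagonal
coefficients modulo $2$, so it is multiplicative for $\boxtimes$.

\smallskip\noindent{\bf The seven tensors.}
Let $p_1=u_2u_3$, $p_2=u_3u_1$ and $p_3=u_1u_2$, a basis of $\ext^2E\subset\Sigma$. For
$0\neq c\in\{0,1\}^3$ we put
$$
u_c=\sum c_iu_i\in E,\qquad y_c=\sum c_ip_i^*\in\Sigma^* .
$$
The value $y_c(x)$ is the coefficient of $u_1u_2u_3$ in $u_cx$. So $y_c$ vanishes on the
kernel of $u_c$, and $u_c$ and $y_c$ have the same kernel on $\ext^2E$. Choose a basis
$a_c,b_c$ of this last kernel such that, in $\ext^2\Sigma$,
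\begin{equation}\label{eq:ab}
a_c\wedge b_c=c_1\,p_2\wedge p_3+c_2\,p_3\wedge p_1+c_3\,p_1\wedge p_2 .
\end{equation}
Explicitly, we take
$$
(a_c,b_c)=
\begin{cases}
(p_2,\ p_3)&\text{for }c=(1,0,0),\\
(p_2-p_1,\ p_3)&\text{for }c=(1,1,0),\\
(p_1-p_2,\ p_2-p_3)&\text{for }c=(1,1,1),
\end{cases}
$$
and we obtain the other four pairs by permuting the indices cyclically. By inspection,
\begin{equation}\label{eq:cubic}
\Phi(a_c\otimes b_c\otimes y_c)=c_1c_2c_3 .
\end{equation}

Next let $\theta_0=f_1\otimes f_1\otimes f_2^*$. The element $\epsilon_{21}$ is a product of
two orthogonal vectors, so it lies in the Lie algebra of $G_{\Q_2}$. Its action on
$\theta_0$ gives
$$
\theta=f_2\otimes f_1\otimes f_2^*+f_1\otimes f_2\otimes f_2^*-f_1\otimes f_1\otimes f_1^* .
$$
This tensor is symmetric in the first two factors, and $\Phi(\theta)=1$. We define
$$
\tau_c=(a_c\otimes b_c\otimes y_c)\boxtimes\theta\boxtimes
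(\kappa\otimes\kappa\otimes\kappa^*).
$$

We claim that $\tau_c\in M_{u_c}$. By construction, $\tau_c$ lies in
$W_{u_c}\otimes W_{u_c}\otimes W_{u_c}^\perp$. Let $\tau_c^0$ be defined like $\tau_c$, with
$\theta_0$ in place of $\theta$. Choose $i\leq 3$ with $c_i=1$. The pairs $(u_c,u_i')$ and
$(u_4,u_4')$ are orthogonal to each other, and $\lambda_{u_c}(s)\lambda_{u_4}(t)$ multiplies
$\tau_c^0$ by $s^3t^3$. Suppose that $\bar\tau_c^0$ has a nonzero component in an
irreducible constituent with highest weight $\mu$. That constituent then has a weight of the
form $(\frac32,\frac32,\dots)$, so $\mu_1+\mu_2\geq3$. This forces $\mu_1=\mu_2=\frac32$.
Hence $\bar\tau_c^0\in R\otimes\Q_2$. Applying $\epsilon_{21}$, we get
$\bar\tau_c\in R\otimes\Q_2$. Since $R$ is saturated, the claim follows.

\smallskip\noindent{\bf The relation.}
By Lemma \ref{lem:approx}, the tensor
$$
\tau=\sum_{c\neq0}(-1)^{c_1+c_2+c_3}\,\tau_c
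$$
lies in $M\otimes\Z_2$. Both $\theta$ and $\kappa\otimes\kappa\otimes\kappa^*$ are symmetric
in the first two factors. So the antisymmetrization of $\tau_c$ in these factors is
$$
\big((a_c\otimes b_c-b_c\otimes a_c)\otimes y_c\big)\boxtimes\theta\boxtimes
(\kappa\otimes\kappa\otimes\kappa^*).
$$
By \eqref{eq:ab}, this is a homogeneous quadratic function of $c$. Every quadratic monomial
omits one of the three variables, so its alternating sum over $\{0,1\}^3$ is zero. Hence
$\bar\tau=0$. On the other hand, $\Phi(\tau_c)=c_1c_2c_3$ by \eqref{eq:cubic}, and so
$\Phi(\tau)=1$.
\end{proof}

\begin{rem}\label{rem:limits}
The factor $\theta$ serves to move the relation into $R$. Representations with
$\mu_2=\frac12$ do carry infinitesimal normal functions \cite{KK}, and the proof of Lemma
\ref{lem:torsion} fails for them. All constituents of $L_\C\otimes H_\C$ are of this kind.
This is why the method does not apply to the cohomological form of the Kuga--Satake embedding
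mentioned in the introduction.
\end{rem}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Propositions \ref{prop:criterion} and \ref{prop:relation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:IHC}]
Write $C=\Cl(L)=C^+\oplus C^-$, and denote localization at $2$ by a subscript $(2)$. We show
that there is a Clifford lattice $P$ such that $A_P\times\hat A_P$ is a direct factor of
$A$, up to an isogeny of odd degree.

As in the proof of Lemma \ref{lem:approx}, there is an isotropic vector $e_1\in L_{(2)}$
which is $2$-adically close to $u_1$. It has odd pairing with some vector of $L_{(2)}$, so
it lies in a hyperbolic plane $\langle e_1,e_1'\rangle\subset L_{(2)}$. The orthogonal
complement of this plane is indefinite and has rank at least $8$ modulo $2$. By the same
argument it contains a hyperbolic plane $\langle e_2,e_2'\rangle$.

The elements $\varepsilon_i=e_ie_i'$ are commuting idempotents in $C^+_{(2)}$. The element
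$e_i+e_i'\in C^-_{(2)}$ is a unit. Conjugation by it exchanges $\varepsilon_i$ with
$1-\varepsilon_i$ and fixes the other idempotent. Put
$P=C\cap C_{(2)}\varepsilon_1\varepsilon_2$. Right multiplication by these units gives
$$
C_{(2)}\simeq P_{(2)}^{\oplus4},\qquad
C^+_{(2)}\simeq\big(C^+_{(2)}\varepsilon_1\varepsilon_2\oplus
C^-_{(2)}\varepsilon_1\varepsilon_2\big)^{\oplus2}=P_{(2)}^{\oplus2},
$$
as left modules over $C$ and over $C^+$, respectively.

Let $x\mapsto x^t$ be the anti-involution of $C$ which is the identity on $L$. It makes the
dual of a Clifford lattice into a Clifford lattice. Since $\gamma^t=\gamma^{-1}$ for
$\gamma\in G$, we have $A_{P^*}=\hat A_P$. Choose a basis of $L$, and let $v_I$ be the
corresponding monomial basis of $C$. The coefficient of the top monomial in $v_I^tv_J$
vanishes unless $I\cup J$ contains all indices, and it is $\pm1$ if $J$ is the complement of
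$I$. The pairing given by the top coefficient of $x^ty$ is therefore perfect, and
$C^*\simeq C$ as left $C$-modules.

The Krull--Schmidt theorem over $\Z_2$ now gives $P^*\otimes\Z_2\simeq P\otimes\Z_2$.
Approximating such an isomorphism by an element of $\Hom_C(P,P^*)$, we obtain an isogeny
$A_P\to\hat A_P$ of odd degree. Put $Y=A_P\times\hat A_P$. Up to isogenies of odd degree, the
even Kuga--Satake variety is $Y$ and the Kuga--Satake variety is $Y\times Y$.

In both cases there are homomorphisms $i\colon Y\to A$ and $j\colon A\to Y$ such that
$j\circ i$ is multiplication by an odd integer. The classes $j^*(p^2/2)$ and $i_*\rho$ are
integral Hodge classes on $A$. If an odd multiple of one of them were algebraic, we could
apply $i^*$, respectively $j_*$, and contradict Theorem \ref{thm:main} for $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ks}]
The lattice $V$ is even and has rank at least $22$ modulo $2$. Let $L=h^\perp$, and regard
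$H=\Cl(V)$ as a Clifford lattice for $L$. By the local Torelli theorem, the local
deformation space of any point of the moduli space is an open ball $\mathcal U\subset\DD$.
After shrinking, the family $X_z\times Y_z$ is smooth and projective over $\mathcal U$.

Fix an odd integer $m$. Consider the set of $z\in\mathcal U$ for which $m\cdot\ks$ is
induced by an integral cycle. By the properness of relative Hilbert schemes, it is a
countable union of closed analytic subsets. It suffices to find one point of $\mathcal U$
outside this set.

Choose $v_0\in L$ with $Q(v_0)$ odd. Then $Q(v)$ is odd for all $v\in v_0+2L$, and the lines
spanned by these vectors are dense in $\mathbb P(L_\R)$. We can therefore choose $v\in L$
such that $Q(v)$ is odd and negative, and such that the hyperplane $v^\perp$ meets
$\mathcal U$. The lattice $L'=v^\perp\cap L$ has two positive directions and is large, and
$H$ is a Clifford lattice for $L'$. Let $z\in\mathcal U\cap v^\perp$ be very general, so
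that Theorem \ref{thm:main} applies to $A_z$.

At the point $z$, the class $v$ is the class of a divisor on $X_z$. If $m\cdot\ks$ were
induced by an integral cycle, then $m\cdot\ks(v)\in H_2(Y_z,\Z)$ would be algebraic. The
vector $v$ anticommutes with the period $\sigma$. So left multiplication by $v$ preserves
$\sigma H_\C$ and defines an endomorphism of $A_z$. Since $v^2=Q(v)$, we have
$$
(v\times\mathrm{id})_*\,\ks(v)=Q(v)\,\rho .
$$
The odd multiple $mQ(v)\rho$ would then be algebraic, which contradicts Theorem
\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Jac}]
By the proof of Theorem \ref{thm:IHC}, it is enough to treat the varieties $A=A_H$ of
Theorem \ref{thm:main}. For an abelian variety $B$, let $\rho_B\in H_2(B\times\hat B,\Z)$ be
the class of the identity of $H_1(B,\Z)$. If $B$ is the Jacobian of a curve $D$, then
$\rho_B$ is, up to sign, the class of the cycle $\Delta_D-D\times\{0\}-\{0\}\times D$ on
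$B\times B$. Hence $\rho_J$ is algebraic for every product of Jacobians $J$.

Let $i\colon A\to J$ and $j\colon J\to A$ be homomorphisms with $j\circ i=m$. Then
$(j\times\hat\imath)_*\rho_J=m\rho_A$ is algebraic. By Theorem \ref{thm:main}, the integer
$m$ is even.
\end{proof}

\begin{thebibliography}{EGFS}

\bibitem[BB]{BB} W.~Baily and A.~Borel, \emph{Compactification of arithmetic quotients of
bounded symmetric domains}, Ann. of Math. 84 (1966).

\bibitem[BGF]{BGF} T.~Beckmann and O.~de Gaay Fortman, \emph{Integral Fourier transforms and
the integral Hodge conjecture for one-cycles on abelian varieties}, Compos. Math. 159 (2023).

\bibitem[Bo]{Bo} A.~Borel, \emph{Some metric properties of arithmetic quotients of symmetric
spaces and an extension theorem}, J. Differential Geom. 6 (1972).

\bibitem[CV]{CV} L.~Charlap and A.~Vasquez, \emph{The cohomology of group extensions},
Trans. Amer. Math. Soc. 124 (1966).

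\bibitem[EGFS]{EGFS} P.~Engel, O.~de Gaay Fortman and S.~Schreieder, \emph{Matroids and the
integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[ES]{ES} P.~Engel and S.~Schreieder, \emph{On the degree of subvarieties on abelian
varieties}, arXiv:2606.31894.

\bibitem[Fe]{Fe} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Fl]{Fl} S.~Floccari, \emph{K3 surfaces associated with varieties of generalized
Kummer type}, Geom. Topol. 30 (2026), 1129--1154.

\bibitem[Gr]{Gr} M.~Green, \emph{Griffiths' infinitesimal invariant and the Abel--Jacobi
map}, J. Differential Geom. 29 (1989).

\bibitem[Ha]{Ha} B.~Harris, \emph{Harmonic volumes}, Acta Math. 150 (1983).

\bibitem[KK]{KK} R.~Keast and M.~Kerr, \emph{Normal functions over locally symmetric
varieties}, SIGMA 14 (2018), paper 116.

\bibitem[Ko]{Ko} B.~Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil
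theorem}, Ann. of Math. 74 (1961).

\bibitem[KS]{KS} M.~Kuga and I.~Satake, \emph{Abelian varieties attached to polarized
K3-surfaces}, Math. Ann. 169 (1967).

\bibitem[LS]{LS} Y.~Lekili and N.~Sheridan, \emph{Rigidity, flexibility, and a sign error},
arXiv:2610.30976.

\bibitem[Ni]{Ni} V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their
applications}, Math. USSR Izv. 14 (1980).

\bibitem[No]{No} M.~Nori, \emph{Algebraic cycles and Hodge theoretic connectivity},
Invent. Math. 111 (1993).

\bibitem[O]{O} OpenAI, \emph{Algebraicity of Kuga--Satake correspondences for K3 surfaces},
preprint, October 2026.

\bibitem[Pa]{Pa} K.~Paranjape, \emph{Abelian varieties associated to certain K3 surfaces},
Compositio Math. 68 (1988).

\bibitem[SS]{SS} S.~Schreieder and A.~Soldatenkov, \emph{The Kuga--Satake construction under
degeneration}, J. Inst. Math. Jussieu 19 (2020).

\bibitem[To]{To} B.~Totaro, \emph{Complex varieties with infinite Chow groups modulo 2},
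Ann. of Math. 183 (2016).

\bibitem[V1]{V1} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II},
Cambridge University Press, 2003.

\bibitem[V2]{V2} C.~Voisin, \emph{Footnotes to papers of O'Grady and Markman},
Math. Z. 300 (2022).

\bibitem[V3]{V3} C.~Voisin, \emph{Cycle classes on abelian varieties and the geometry of the
Abel--Jacobi map}, Pure Appl. Math. Q. 20 (2024).

\end{thebibliography}

\end{document}
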